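\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}(n)}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\hd}[1]{\par\medskip\noindent{\bf #1}}

\begin{document}
\title{Ordering time for the two-dimensional Potts model}
\author{Claude}
\date{Autonomous unpublished manuscript}

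\begin{abstract}
We study the Glauber dynamics of the $q$-state Potts model on the $n\times n$ torus, for every $q\ge2$ and every temperature below the critical one. We prove that from any initial configuration the dynamics reaches a mixture of the $q$ pure phases in time polynomial in $n$. Exactly $q$ eigenvalues of the generator are exponentially small, and all others are at least inverse polynomial. Consequently the dynamics mixes in polynomial time when started from independent uniform colors. In particular, the honeycomb patterns that have long been proposed as traps when $q\ge3$ have polynomial lifetime. The proof moves interfaces by cutting them into boundedly many arcs and reassembling the arcs, and it needs no monotonicity of the dynamics.
\end{abstract}
\maketitle

\section{Introduction}

A configuration of the $q$-state \emph{Potts model} on the torus $\T=(\Z/n\Z)^2$ gives each site $x$ a color $\sigma_x\in\{1,\dots,q\}$. Its Gibbs probability is
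\[
\mu(\sigma)=Z^{-1}e^{-\beta H(\sigma)},
\]
where $H(\sigma)$ counts the edges whose endpoints have different colors. The case $q=2$ is the Ising model. When $\beta>\beta_c=\log(1+\sqrt q)$, a typical configuration is a sea of one color with islands of diameter $O(\log n)$. Conditioning on the color of the sea gives the \emph{pure phases} $\mu^1,\dots,\mu^q$, defined precisely in Section~\ref{sec:prelim}.

In the \emph{Glauber dynamics}, each site is resampled at rate one from its conditional law given its neighbors. (In discrete time, all times below are multiplied by $n^2$.) Passing from one pure phase to another takes time exponential in $n$. We ask whether this is the only slow process: does the system reach a pure phase in polynomial time, whatever domains it starts with? The question has three sources.

The first is the study of interface motion at low temperature. Martinelli and Sinclair~\cite{MS} proved polynomial mixing for a single solid-on-solid interface, as a step towards understanding how Ising contours disappear. Their bound was sharpened in~\cite{CMT}. For the Ising model in a square with plus boundary, the bounds of~\cite{Mar,MT,LMST} led to a quasi-polynomial mixing time, and Ganguly and Gheissari~\cite{GG} have recently proved a polynomial one. These works use monotonicity to reduce the problem to extremal initial states, and the boundary condition selects the final phase. Both features are missing here.

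The second is the \emph{quench}, in which the dynamics starts from independent uniform colors. For the Ising model, rapid convergence is known from a randomly chosen ground state (Gheissari and Sinclair~\cite{GS}) and from sufficiently biased product measures (Gheissari and Sly~\cite{GSly}). In both cases the initial state already selects a phase. The Potts model is posed as an open problem in~\cite{GS}, even for ground-state initializations, with the lack of monotonicity identified as a major obstacle. The random-cluster dynamics is known to be fast~\cite{BS}, but it does not see domain walls between colors.

The third is that for $q\ge3$ the answer is unclear even heuristically. Three domains can meet at a point, and the torus can be tiled by hexagonal domains with straight walls and balanced junctions. Curvature does not move such a honeycomb. Lifshitz~\cite{Lif} and Safran~\cite{Saf} suggested that patterns of this kind impede ordering, and simulations find them as long-lived states~\cite{FC} or, at zero temperature, as final states~\cite{DR}.

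Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of minus the generator, and let $\nu_t$ be the law of the dynamics at time $t$. We prove the following.

\begin{theorem}\label{thm:main}
For every $q\ge2$ and $\beta>\beta_c$ there is a constant $C$ such that, for all large $n$:
\begin{enumerate}
\item[(a)] $\lambda_{q-1}\le e^{-n/C}$ and $\lambda_q\ge n^{-C}$.
\item[(b)] For every initial configuration and every $t\ge n^C$, the law $\nu_t$ is within total variation distance $C/n$ of a convex combination of $\mu^1,\dots,\mu^q$.
\item[(c)] If $\nu_0$ is invariant under permutations of the colors, for example uniform, then $\|\nu_t-\mu\|_{\rm TV}\le e^{-t/n^C}$ for all $t\ge n^C$.
\end{enumerate}
\end{theorem}

The first inequality in (a) is the familiar bottleneck, included for contrast. The main content is the case $q\ge3$, where we know of no earlier subexponential bound for (b) or (c). Our exponent $C$ is not explicit, and we make no attempt to find the true power of $n$.

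The proof has three stages.
\par\medskip\noindent
(1) We erase all contours of less than logarithmic size and call the result the \emph{skeleton}. It suffices to study local moves of the skeleton (Section~\ref{sec:skeleton}).
\par\smallskip\noindent
(2) A window of side $K\log n$ equilibrates in polynomial time. Whatever its boundary condition, its center then shows one phase, one straight interface, or one balanced triple junction. Anything else, which we call a \emph{defect}, has probability $n^{-cK}$. So we may assume that the skeleton is a network of thin, well separated curves.
\par\smallskip\noindent
(3) We deform every nonempty network into one with a defect, changing probabilities by a factor much smaller than $n^{cK}$ (Section~\ref{sec:single}). Hence no nonempty network is a trap.
\par\medskip
Stage (3) is the heart of the paper. A deformation may take polynomially many steps, so we cannot afford even a constant loss per step. We rely on two ingredients.
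\par\smallskip\noindent
(i) \emph{Rearrangement.} We cut interfaces into a bounded number of arcs and translate the arcs, keeping their microscopic structure. Probability is lost only at the cuts. The cuts slide along the interfaces but their number stays bounded, so the losses do not accumulate (Proposition~\ref{prop:block}).
\par\smallskip\noindent
(ii) \emph{Shrinking a hexagon.} A cell of an ideal honeycomb can shrink without changing the total wall length, as Villain observed in another context~\cite{Vil}. A microscopic honeycomb has wiggly walls, and imitating this motion naively leaves gaps proportional to the distance traveled. We show that the six sides of a cell can nevertheless be reassembled \emph{exactly} into a smaller cell with six legs. The closing conditions are eight equations in nine unknowns (Lemma~\ref{lem:hex}).
\par\medskip
Stages (1) and (2) build on earlier work. Separating an interface from its small bubbles, and paying a polynomial price for strips of logarithmic width, are also steps in~\cite{GG}. Our description of the center of a window adapts the Steiner forest analysis of Coquille, Duminil-Copin, Ioffe and Velenik~\cite{CDIV}. The idea of exploiting local equilibrium in a slowly mixing chain is in the spirit of~\cite{LMRRW}, and our congestion estimates are of the canonical path type~\cite{JS}.

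\section{Preliminaries}\label{sec:prelim}

We fix $q$ and $\beta>\beta_c$, take $n$ large, and use two logarithmic scales,
\[
r=\kappa\log n,\qquad L=K\log n .
\]
The constant $\kappa\ge1$ is fixed in this section, and $K\gg\kappa$ is chosen last. Constants $c,C>0$ depend only on $q,\beta$, whereas $\poly$ is a power of $n$ whose exponent may also depend on $K$. We identify configurations with periodic colorings of $\Z^2$. Distances are Euclidean unless stated otherwise, and $B(z,s)$ is the disc of radius $s$ about $z$. We write $\|\cdot\|$ for the norm of $L^2(\mu)$, $\mu(f;A)=\mu(f1_A)$, and $\cE(g)=\sum_x\mu(\Var_xg)$ for the Dirichlet form.

\hd{Contours and skeletons.}
A plaquette (unit square) is \emph{bad} if its four corners do not all have the same color. Two plaquettes are \emph{linked} if they share a side whose endpoints have different colors. A \emph{contour} is a connected component of bad plaquettes under linking. It is \emph{small} if its diameter in the plane is less than $r$, and \emph{large} otherwise. Let $\Gamma(\sigma)$ be the set of bad plaquettes, each decorated with its corner colors, and let $F(\sigma)$ be the set of their corners. A nonconstant $\sigma$ is determined by $\Gamma(\sigma)$.

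The sites bordering a bounded contour from the outside share one color. To \emph{erase} the contour is to give this color to all the sites it encloses. This removes the contour and those inside it, and leaves the others unchanged. Let $\sigma^{[t]}$ be the result of erasing all contours of diameter less than $t$. The \emph{skeleton} of $\sigma$ is $\hat\sigma=\sigma^{[r]}$. We put
\[
\hat\mu(\zeta)=\mu(\hat\sigma=\zeta),\qquad \bar g=\mu(g\mid\hat\sigma),\qquad \mu^a=\mu(\,\cdot\mid\hat\sigma\equiv a).
\]

\hd{Weights.}
For $D\subsetneq\T$, let $\mu_D$ and $Z(D)$ be the Gibbs measure and partition function with color $1$ imposed off $D$. Suppose $D\cap F(\xi)=\emptyset$. Then $\mu_D^\xi:=\mu(\,\cdot\mid\sigma=\xi\text{ off }D)$ is the image of $\mu_D$ under the map that exchanges the colors $1$ and $\xi_x$ at each site $x$. The contours of a sample are those of $\xi$ together with those of the sample from $\mu_D$. In particular, for nonconstant $\xi$,
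\begin{equation}\label{eq:W}
W(\xi):=\mu\bigl(\Gamma(\xi)\subset\Gamma(\sigma)\bigr)=Z^{-1}e^{-\beta H(\xi)}\,Z(\T\setminus F(\xi)).
\end{equation}
Call $D$ \emph{anchored} if its complement contains a connected set of diameter at least $r$. The next lemma is proved in Appendix~\ref{app:eq}.

\begin{lemma}\label{lem:pure}
If $\kappa$ is large enough, the following hold for anchored $D,D'$.
\begin{enumerate}
\item[(a)] Under $\mu_D$, a large contour exists with probability at most $n^{-10}$.
\item[(b)] If $D$ and $D'$ coincide within distance $r$ of a set $A$, the laws of $\sigma_A$ under $\mu_D$ and $\mu_{D'}$ are within $n^{-10}$ in total variation.
\item[(c)] $Z(D\setminus\{x\})/Z(D)=\mu_D(\sigma_x=1)\in[1/q,1]$.
\end{enumerate}
\end{lemma}

Given $\hat\sigma=\zeta$ with $\zeta$ nonconstant, $\sigma$ has the law $\mu^\zeta_{\T\setminus F(\zeta)}$ conditioned to create no new large contour. So part (a) gives
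\begin{equation}\label{eq:skw}
\tfrac12W(\zeta)\le\hat\mu(\zeta)\le W(\zeta).
\end{equation}

\hd{Poincar\'e inequalities.}
We use two standard tools. The first is the cutwidth bound (see~\cite{BKMP}).

\begin{lemma}\label{lem:rows}
If $V$ is contained in a union of $h$ rows, then $\|g-\mu(g\mid\sigma_{V^c})\|^2\le Cn^2e^{Ch}\cE(g)$.
\end{lemma}
\begin{proof}
Order $V$ column by column. Take two independent samples given $\sigma_{V^c}$, and turn the first into the second one site at a time. An initial segment is joined to the rest of $V$ by $O(h)$ edges, so exchanging the two samples on it changes their joint weight by at most $e^{Ch}$. Each intermediate configuration therefore has law at most $e^{Ch}\mu$. Now apply Cauchy--Schwarz to the telescoping sum.
\end{proof}

\begin{lemma}\label{lem:couple}
Let $P_1,\dots,P_m$ be conditional expectations on a finite probability space $(\Omega,\pi)$. Suppose that when the corresponding resamplings are performed in order, any two initial states can be coupled with probability at least $15/16$. Then $\|g-\pi g\|_2\le2\sum_i\|g-P_ig\|_2$.
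\end{lemma}
\begin{proof}
With $P=P_1\cdots P_m$, the operator $P-\pi$ has norm at most $1/8$ on $L^\infty$ and at most $2$ on $L^1$, hence at most $1/2$ on $L^2$. Also $\|g-Pg\|_2\le\sum_i\|g-P_ig\|_2$.
\end{proof}

\hd{Surface tension.}
We assume the basic theory of the random-cluster model~\cite{Gri}. In the Edwards--Sokal coupling, each contour lies in a cluster of the dual model, which is subcritical~\cite{BDC}. Let $\phi$ be the infinite-volume dual measure. We use two published facts.
\begin{enumerate}
\item[(F1)] \cite{BDC,DRT} In a square of radius $s\ge1$ with any boundary condition, the center is dual-connected to the boundary with probability at most $e^{-cs}$.
\item[(F2)] \cite{CIV} The limit $\tau(x)=-\lim_k k^{-1}\log\phi(0\leftrightarrow\lfloor kx\rfloor)$ is a norm whose unit ball is strictly convex and has smooth boundary.
\end{enumerate}
The norm $\tau$ has the symmetries of the lattice, and $\phi(0\leftrightarrow x)\le e^{-\tau(x)}$ by FKG. We call $\nabla\tau(T)$ the \emph{force} of the direction $T$. By (F2), the dual unit ball $\cW$ is strictly convex, and $T\mapsto\nabla\tau(T)$ is an odd, order-preserving homeomorphism from the circle onto $\partial\cW$. A \emph{tripod} is a union of three rays from a point whose forces sum to zero. The reflection of a tripod in a point is a tripod.

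\begin{lemma}\label{lem:tripod}
There is $\theta_0>0$ such that the three angles of every tripod lie in $[2\theta_0,\pi-\theta_0]$. Moreover, one direction of a tripod determines the other two, in a uniformly continuous way.
\end{lemma}
\begin{proof}
Three points of $\partial\cW$ with sum zero are not collinear with the origin, so they lie in no closed half-plane bounded by a line through it. The same then holds for the three directions. Given one force $f$, the other two lie in $\partial\cW\cap(\partial\cW-f)$, which has at most two points by strict convexity. Both claims now follow by compactness.
\end{proof}

\hd{Networks.}
A \emph{network} is a locally finite family of piecewise smooth simple curves in the plane, called \emph{edges}, with a coloring of the complementary faces. Three edges end at each \emph{vertex}, edges are otherwise disjoint and have no other endpoints, and the two sides of an edge have different colors. A \emph{model} is a network that is empty, a line, or a tripod. A configuration is \emph{$u$-close} to a network in a region if it agrees with the face coloring at all sites of the region farther than $u$ from the network.

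\section{The Skeleton Dynamics}\label{sec:skeleton}

We first show that the small contours equilibrate quickly, whatever the skeleton.

\begin{theorem}\label{thm:fiber}
For every $g$, $\ \|g-\bar g\|^2\le\poly\,\cE(g)$.
\end{theorem}
\begin{proof}
Let $J$ be a band of $O(r)$ consecutive rows of plaquettes. Let $\sigma^J$ be obtained by erasing the small contours contained in $J$, and let $P_J$ be conditional expectation given $\sigma^J$. Since $\sigma^J$ determines $\hat\sigma$, the resampling $P_J$ preserves the skeleton. Since it determines the spins outside $J$, Lemma~\ref{lem:rows} gives $\|g-P_Jg\|^2\le\poly\,\cE(g)$.

For a possible value $\xi$ of $\sigma^J$, let $D$ be the set of sites whose four plaquettes lie in $J$ and are not bad for $\xi$. The event $\sigma^J=\xi$ says exactly that $\sigma=\xi$ off $D$ and that no new large contour is created. By Lemma~\ref{lem:pure}(a), the conditional law is within $n^{-10}$ of $\mu_D^\xi$.

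Partition the torus into bands of height between $12r$ and $24r$. The \emph{core} of a band consists of the sites within $3r$ of its midline. Take two configurations with the same skeleton $\eta$, and resample each band $J$. Inside $J$, both versions of $\sigma^J$ coincide with $\eta$ except within $r+2$ of the boundary. By Lemma~\ref{lem:pure}(b), the two updates can be coupled to agree on the core, except with probability $3n^{-10}$.

Next resample each band $J$ that runs from one midline to the next. The only small contours of $\sigma^J$ that meet $J$ cross one of these midlines. So the restriction of $\sigma^J$ to $J$ is determined by $\eta$ and the spins in the two cores. The two conditional laws on $J$ are thus equal, and after these updates the configurations agree everywhere. Apply Lemma~\ref{lem:couple} on each fiber $\{\hat\sigma=\eta\}$ and sum over $\eta$.
\end{proof}

This lets us use canonical paths of skeletons. Two nonconstant skeletons are \emph{neighbors} if they agree outside a union of at most $100$ lattice squares of side $L$.

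\begin{lemma}\label{lem:paths}
Let $\cA,\cB$ be sets of nonconstant skeletons. Suppose each $\eta\in\cA$ is joined to $\cB$ by a path of at most $n^6$ neighboring skeletons. Suppose also that for every $\zeta$, the $\eta$ whose paths contain $\zeta$ have total $\hat\mu$-mass at most $\Theta\hat\mu(\zeta)$. Then
\[
\mu(\bar g^2;\hat\sigma\in\cA)\le2\Theta\,\mu(\bar g^2;\hat\sigma\in\cB)+\Theta\,\poly\,\cE(g).
\]
\end{lemma}
\begin{proof}
Let $S$ be a union of $100$ such squares, and let $A$ be the set of sites farther than $2r$ from $S$. Let $\cG_S$ be generated by the restriction of $\hat\sigma$ to $S^c$ and by the event that $\hat\sigma$ is constant. On an atom of $\cG_S$ consisting of nonconstant skeletons, apply Lemma~\ref{lem:couple} with $P_1=\mu(\,\cdot\mid\hat\sigma)$ and $P_2=\mu(\,\cdot\mid\cG_S,\sigma_A)$. By Lemma~\ref{lem:pure}, the first resampling couples the spins on $A$ with high probability, and the second then couples everything. Theorem~\ref{thm:fiber} and Lemma~\ref{lem:rows} bound the two resulting terms.

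There are polynomially many sets $S$. Hence the function $R=\sum_S(\bar g-\mu(g\mid\cG_S))^2$ of the skeleton satisfies $\mu(R;\hat\sigma\text{ nonconstant})\le\poly\,\cE(g)$. Neighbors $\zeta,\zeta'$ lie in one atom of some $\cG_S$, so $(\bar g(\zeta)-\bar g(\zeta'))^2\le2R(\zeta)+2R(\zeta')$. Along a loop-erased path from $\eta$ to $\eta'\in\cB$ we get
\[
\bar g(\eta)^2\le2\bar g(\eta')^2+8n^6\sum_{\zeta\in\text{path}}R(\zeta).
\]
Multiply by $\hat\mu(\eta)$ and sum.
\end{proof}

The last ingredient of this section is an equilibrium statement, proved in Appendix~\ref{app:reg}.

\begin{proposition}\label{prop:reg}
There is $M$ such that for every $\eps>0$ there is $c_\eps>0$ with the following property. Let $L$ be large, let $t\le L$, and let $Q$ be the square of radius $3ML$ about a site $z$. Given any spins outside $Q$, the probability that $\sigma^{[t]}$ is not $\eps L$-close to a model in $B(z,L)$ is at most $e^{-c_\eps L}+CL^2e^{-ct}$.
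\end{proposition}

Let $\cB(\eps,t)$ be the set of skeletons $\zeta$ such that, for some site $z$, $\zeta^{[t]}$ is not $\eps L$-close to a model in $B(z,L)$.

\begin{corollary}\label{cor:reg}
For $r\le t\le L$,
\[
\mu\bigl(\bar g^2;\hat\sigma\in\cB(\eps,t)\bigr)\le2n^2\bigl(e^{-c_\eps L}+CL^2e^{-ct}\bigr)\|g\|^2+\poly\,\cE(g).
\]
\end{corollary}
\begin{proof}
By Jensen's inequality we may replace $\bar g$ by $g$. For each $z$, put $g_Q=\mu(g\mid\sigma_{Q^c})$ and use $g^2\le2g_Q^2+2(g-g_Q)^2$. Bound the first term by Proposition~\ref{prop:reg} and the second by Lemma~\ref{lem:rows}. Then sum over $z$.
\end{proof}

We take $\kappa$ large enough that $e^{-cr}\le n^{-10}$ here.

\section{The Single-Site Dynamics}\label{sec:single}

Let $\Pi g=\bar g\,1_{\{\hat\sigma\text{ constant}\}}$. This is an orthogonal projection of rank $q$. We will deduce Theorem~\ref{thm:main} from the following inequality.

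\begin{theorem}\label{thm:key}
If $K$ is large enough, then $\|g-\Pi g\|^2\le n^{-2}\|g\|^2+\poly\,\cE(g)$ for every $g$.
\end{theorem}

Put $\theta_1=\theta_0/10$, $C_0=10/\theta_0$ and $\ell=L/(1000C_0)$. We will choose small constants $\theta$ (in Section~\ref{sec:hex}), then $\delta$, then $\eps$, and finally $K$. The first two depend only on $q,\beta$. Constants denoted $c,C$ never depend on $\eps$. Put $w=\eps L$, and take $K$ so large that $w\ge r$. The scales are thus
\[
r\le w\ll\delta L\ll\ell\ll L .
\]
A skeleton is \emph{regular} if it is not in $\cB(\eps,r)$, that is, if it is $w$-close to a model $\chi_z$ in every disc $B(z,L)$.

\subsection{From skeletons to networks}

A network is \emph{tame} if:
\begin{enumerate}
\item[(T1)] along any arc of an edge of length at most $\ell$, the tangent varies by at most $\theta_1$;
\item[(T2)] at each vertex the edges leave in directions within $\theta_1$ of those of a tripod, and distinct vertices are at distance at least $\ell$;
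\item[(T3)] two points of the network at distance $d<\ell$ are joined in it by a path of length at most $C_0d$.
\end{enumerate}
Models are tame. In a disc of radius $c\ell$, a tame network lies on one nearly straight arc, or on three such arcs from a vertex. This has the following consequence.
\begin{enumerate}
\item[$(\star)$] Let $1\le u\le c\ell$, and let a configuration be $u$-close to two tame networks in a disc. Then, farther than $Cu$ from the boundary of the disc, every point of either network is within $Cu$ of the other network, and every vertex is within $Cu$ of a vertex of the other.
\end{enumerate}
Indeed, within $Cu$ of a point of the first network, each of the two or three colors meeting there appears at a site farther than $u$ from both networks. The second network must show the same colors at those sites.

\begin{lemma}\label{lem:net}
For each regular skeleton $\eta$ there is a periodic tame network $\cN$ such that, with $w_1=Cw$:
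\begin{enumerate}
\item[(i)] $\eta$ is $w_1$-close to $\cN$ everywhere;
\item[(ii)] in each disc $B(z,L/2)$, $\cN$ consists of one arc along each line or ray of $\chi_z$, within distance $w_1$ of it and with tangents within $C\eps$ of its direction.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the vertices of the models $\chi_z$ that lie in $B(z,0.9L)$. By $(\star)$, any two of them are either within $Cw$ or at least $0.8L$ apart. Choose one from each group, periodically. These are the vertices of $\cN$.

Let $\lambda=cL$ be so small that, farther than $L/100$ from these vertices, the local model is empty or a line in every disc of radius $3\lambda$. Let $h_a$ be the indicator of color $a$ in $\eta$, convolved with a smooth radial bump of radius $\lambda$. In such a disc, $h_a$ and $\lambda\nabla h_a$ differ by $O(\eps)$ from the corresponding functions for the model. If the model is a line between colors $a$ and $b$, its version of $h_a-h_b$ is monotone across the line and vanishes on it with gradient of order $1/\lambda$. By the implicit function theorem, $\{h_a=h_b>1/3\}$ is locally a single smooth curve, within $Cw$ of the line and with tangent within $C\eps$ of it. For other pairs of colors this set is locally empty.

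Take these curves outside the discs of radius $L/100$ about the vertices. In each such disc, join the three arriving curves to the vertex by segments. Color the faces according to the local models, which agree on overlaps. Properties (i) and (ii) follow from $(\star)$, and tameness follows from (ii).
\end{proof}

A tame network has a \emph{defect} if there is a site $z$ at which no model approximates it within $\delta L$. Here approximation means that in $B(z,L/2)$ every point of either network is within $\delta L$ of the other, and every vertex is within $\delta L$ of a vertex of the other.

\begin{lemma}\label{lem:defect}
If $\delta$ is small enough, a tame network has a defect in each of these cases.
\begin{enumerate}
\item[(a)] At distance at least $L/5$ from all vertices, an edge contains two consecutive arcs of length $\ell$. The tangent varies by at most $\theta/10$ on each, and jumps by at least $\theta/4$ between them.
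\item[(b)] Two disjoint edges are at distance $\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (a), an approximating model has no vertex near the corner, so within $2\ell$ of the corner it is a line. The two arcs are not within $\delta L$ of a line once $\delta L\le c\theta\ell$.

In case (b), let $p,p'$ be points of the two edges at distance $\ell$, and let $z$ be the site nearest $p$. An approximating model contains a path of length at most $2C_0\ell$ from near $p$ to near $p'$. Following it and using (T3), we find a path from $p$ to $p'$ in the network, inside $B(z,L/2)$. Since the edges are disjoint, this path contains two distinct vertices. Both are within $\delta L$ of the single vertex of the model, contradicting (T2).
\end{proof}

\subsection{Basic building block}

Let $\cN$ be the network of a regular skeleton, viewed on the torus. A \emph{rearrangement} of $\cN$ is a family of periodic tame networks $(\cN_s)_{0\le s\le s^*}$, with $\cN_0=\cN$ and $s^*\le n^3$, of the following form.
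\begin{itemize}
\item $\cN$ is divided into a fixed part $\gamma_0$, which contains an arc of length $L/2$, and at most $24$ arcs $\gamma_i(s)$, possibly reduced to points.
\item $\cN_s$ is the union of $\gamma_0$ and the translates $\gamma_i(s)+v_i(s)$. Both before and after translation, the arcs do not overlap and have no vertices in their interiors.
\item The endpoints of the arcs and the vectors $v_i(s)$ are $C$-Lipschitz in $s$, and $v_i(0)=0$ unless $\gamma_i(0)$ is a point. Face colors are carried along continuously.
\end{itemize}
A closed curve counts as an arc whose endpoints coincide.

\begin{proposition}\label{prop:block}
Let $\cA$ be the set of regular skeletons whose network has a rearrangement ending in a network with a defect. If $\eps$ is small enough and then $K$ is large enough,
\[
\mu(\bar g^2;\hat\sigma\in\cA)\le n^{-3}\|g\|^2+\poly\,\cE(g).
\]
\end{proposition}

\begin{proof}
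Fix a rearrangement for each $\eta\in\cA$. We turn it into a path of skeletons and apply Lemma~\ref{lem:paths}.

\medskip\noindent\emph{Step 1: layouts.}
A \emph{layout} at time $s$ consists of the arcs $\gamma_i(s)$, one of which may be cut in two at an extra point, and a lattice vector $\bar v_i$ within distance $10$ of $v_i(s)$ for each resulting arc. Put $v_0=\bar v_0=0$. The endpoints of $\gamma_0$ are the points it shares with the other arcs. The \emph{joints} are the endpoints of the sets $\gamma_i+v_i$, $i\ge0$.

Let the \emph{tube} $U_i$ consist of the sites within $3w_1$ of $\gamma_i$ and farther than $\rho=Cw_1$ from its endpoints. A path from one arc to another passes through an endpoint. So by (T3), if $\rho/w_1$ is a large enough constant, $U_i$ is farther than $40w_1$ from all other $\gamma_j$, and $U_i+\bar v_i$ is farther than $40w_1$ from all other $\gamma_j+v_j$. In particular the tubes are more than $30w_1$ apart, both before and after translation.

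Let $\pi_i$ be a permutation that takes the colors on the two sides of $\gamma_i$ in $\cN$ to those on the two sides of $\gamma_i+v_i$ in $\cN_s$. We take it independent of $s$, with $\pi_0$ the identity. Define two configurations:
\begin{itemize}
\item $\xi_x=\pi_i(\eta_{x-\bar v_i})$ on $U_i+\bar v_i$, and $\xi$ is the face coloring of $\cN_s$ elsewhere;
\item $\eta^\circ=\eta$ on the tubes $U_i$, and $\eta^\circ$ is the face coloring of $\cN$ elsewhere.
\end{itemize}
Let $\Gamma_i$ be the set of plaquettes of $\Gamma(\eta)$ with all corners in $U_i$, and let $\Gamma_i'$ be its translated and recolored copy. Along the two long sides of a tube, its contents match the face coloring, by Lemma~\ref{lem:net}(i). Therefore
\begin{equation}\label{eq:pieces}
\Gamma(\eta^\circ)=E\sqcup\bigsqcup_i\Gamma_i,\qquad \Gamma(\xi)=E'\sqcup\bigsqcup_i\Gamma_i',\qquad |E|,|E'|\le Cw .
\end{equation}
More precisely, every plaquette of $E'$ is within distance $20$ of a circle of radius $\rho$ about a joint, or of the part of $\cN_s$ within $2\rho$ of a joint. So $E'$ is contained in at most $C$ connected sets of at most $Cw$ plaquettes each. Since $w\ge\log n$, counting lattice animals shows that the set of positions of $E'$ takes at most $e^{Cw}$ values, over all $\eta$ and all layouts.

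We record three more properties.
\begin{enumerate}
\item[(P1)] For $i\ge1$, $\Gamma_i$ is connected by steps of length at most $30w_1$. This is because $\gamma_i$ is nearly straight on scale $\rho$, and every cross-section of the tube contains a bad plaquette.
\item[(P2)] $\Gamma_0$ contains a linked path of diameter at least $r$, which separates the two sides of an arc of $\gamma_0$. So $\hat\xi$ is nonconstant.
\item[(P3)] Every small contour of $\xi$ meets $E'$. Indeed, a contour that avoids $E'$ lies in one $\Gamma_i'$, so it is a copy of an entire contour of $\eta$ and is large.
\end{enumerate}

\medskip\noindent\emph{Step 2: the path.}
Advance $s$ in steps so small that all endpoints and vectors move by at most $1$. To pass from $s$ to the next time $s'$, treat the arcs one after another. Sweep an extra cut along the arc in unit steps, using the rounded value of $v_i(s')$ behind the cut and that of $v_i(s)$ ahead of it. When all arcs have been treated, replace $s$ by $s'$.

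Each of these operations changes $\xi$ only within $Cw$ of the joints. Elsewhere the contents of the tubes are unchanged, and so are the face colors outside the tubes. Likewise, the first layout differs from $\eta$ only near the joints. Erasing small contours spreads these changes by at most $r+2$. Thus $\eta$, followed by the successive skeletons $\hat\xi$, is a path of neighbors, and it has length at most $n^6$.

\medskip\noindent\emph{Step 3: congestion.}
We first claim that
\begin{equation}\label{eq:compare}
W(\eta^\circ)\le e^{Cw}W(\xi).
\end{equation}
We use \eqref{eq:W}. By \eqref{eq:pieces}, the two energies differ by $O(w)$. Let $F_i$ be the set of corners of $\Gamma_i$. By Lemma~\ref{lem:pure}(c), ignoring the corners of $E$ and $E'$ changes the partition functions by at most $e^{Cw}$. It remains to compare $Z(\T\setminus\bigcup_iF_i)$ with $Z(\T\setminus\bigcup_i(F_i+\bar v_i))$. Start from $Z(\T\setminus F_0)$, and remove the sites of $F_1,F_2,\dots$ one at a time, in corresponding orders in the two cases. All domains are anchored, by (P2). Since the tubes are more than $r$ apart, corresponding domains coincide up to translation within distance $r$ of the site being removed. By Lemma~\ref{lem:pure}(b),(c), corresponding factors have ratio $1+O(n^{-10})$. There are at most $n^2$ factors, which proves \eqref{eq:compare}.

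The \emph{marks} of a layout are the positions of $E'$, the vectors $\bar v_i$, the permutations $\pi_i$, and one plaquette from each nonempty $\Gamma_i'$ with $i\ge1$. They take at most $e^{Cw}$ values. From $\xi$ and the marks we can recover every $\Gamma_i$. Indeed, by (P1) and the separation of the tubes, $\Gamma_i'$ for $i\ge1$ is the component of its marked plaquette in $\Gamma(\xi)\setminus E'$ under steps of length $30w_1$, and $\Gamma_0$ is what remains.

So all the skeletons $\eta$ that produce a given $\xi$ with given marks contain the same set $\bigcup_i\Gamma_i$. Their total mass is at most
\[
\mu\Bigl(\bigcup_i\Gamma_i\subset\Gamma(\sigma)\Bigr)\le e^{Cw}W(\eta^\circ)\le e^{Cw}W(\xi).
\]
Here $\eta^\circ$ comes from any one of them, and the first inequality holds because prescribing $O(w)$ further spins costs at most $e^{Cw}$.

Now fix a skeleton $\zeta$ and the marks, and let $\xi$ range over the configurations that occur with these marks and have $\hat\xi=\zeta$. On the event $\Gamma(\xi)\subset\Gamma(\sigma)$, by (P3), the small contours of $\xi$ are exactly the small contours of $\sigma$ that meet $E'$. These events are therefore disjoint, and all are contained in $\{\Gamma(\zeta)\subset\Gamma(\sigma)\}$. By \eqref{eq:skw}, $\sum_\xi W(\xi)\le W(\zeta)\le2\hat\mu(\zeta)$. Summing over the marks, we see that Lemma~\ref{lem:paths} applies with
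\[
\Theta=e^{C_1w}=e^{C_1\eps L},
\]
where $C_1$ depends on neither $\eps$ nor $K$.

\medskip\noindent\emph{Step 4: the endpoint.}
The last skeleton $\zeta$ is $Cw$-close to $\cN_{s^*}$. Let $\delta'=c\delta$, and take $\eps$ much smaller than $\delta'$. Then $\zeta^{[\delta'L]}$ is $2\delta'L$-close to $\cN_{s^*}$. If it were $\delta'L$-close to a model around the defect, then by $(\star)$ that model would approximate $\cN_{s^*}$ within $\delta L$. Hence $\zeta\in\cB(\delta',\delta'L)$.

By Corollary~\ref{cor:reg}, this set contributes at most $n^3e^{-c_1L}\|g\|^2+\poly\,\cE(g)$, where $c_1>0$ depends only on $\delta'$. Choose $\eps\le c_1/(2C_1)$, and then $K$ so large that $2n^3e^{-c_1L/2}\le n^{-3}$. Lemma~\ref{lem:paths} completes the proof.
\end{proof}

It remains to show that every nonempty network of a regular skeleton can be rearranged into one with a defect. From now on the argument is deterministic geometry.

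\subsection{From a bent edge to a defect}

An edge is \emph{bent} if two of its tangent directions differ by more than $\theta$. We assume $4\theta\le\theta_1$.

\begin{lemma}\label{lem:bent}
If $\cN$ has a bent edge, it has a rearrangement ending in a defect.
\end{lemma}
\begin{proof}
Follow the edge from a suitable point until its tangent first differs from the initial one by at least $\theta$, and discard a length $L$ at each end. By Lemma~\ref{lem:net}(ii), tangents vary by only $C\eps$ over a length $L$. We obtain an arc $\gamma$, parametrized by length on $[0,b]$ with $b\gg L$, at distance at least $L/4$ from all vertices. Its tangents vary by at most $3\theta$, and those at its ends differ by at least $\theta/2$. It projects injectively to the torus, since the tangent is periodic on an edge that closes up.

We carry the first piece of $\gamma$ to the other end. For $s\in[\ell,b]$, replace $\gamma[0,s]$ by
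\[
\gamma[\ell,s]+\gamma(0)-\gamma(\ell)\qquad\text{followed by}\qquad\gamma[0,\ell]+\gamma(s)-\gamma(\ell).
\]
This is again a curve from $\gamma(0)$ to $\gamma(s)$, and for $s=\ell$ it is the original one. Its tangents are tangents of $\gamma$, and its point with a given parameter is within $2\ell$ of the original point. So by Lemma~\ref{lem:net}(ii) the network remains tame. At $s=b$ the two pieces meet in a corner as in Lemma~\ref{lem:defect}(a).
\end{proof}

\subsection{From stripes to a defect}

\begin{lemma}\label{lem:stripe}
If $\cN$ is nonempty and has no vertex and no bent edge, it has a rearrangement ending in a defect.
\end{lemma}
\begin{proof}
On the torus, $\cN$ is a disjoint union of simple closed curves. None is contractible, since none is bent. There are at least two, because a single noncontractible curve does not separate the torus, while its sides have different colors. One of the curves lifts to a Lipschitz graph over a coordinate axis. Translate it parallel to the other axis. Its translates sweep out the torus within time $n$, so there is a first time at which it is at distance $\ell$ from another curve. Until then the network is tame, and at that time Lemma~\ref{lem:defect}(b) applies.
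\end{proof}

\subsection{From a honeycomb to a defect}\label{sec:hex}

\begin{lemma}\label{lem:hex}
Let $\theta$ be small enough, depending only on $\tau$. If $\cN$ has a vertex and no bent edge, it has a rearrangement ending in a defect.
\end{lemma}

\begin{proof}
We write $\theta'$ for quantities that tend to zero with $\theta$ and $\eps$.

\medskip\noindent\emph{Finding a hexagon.}
Start at a vertex and walk along the boundary of a face, keeping the face on the left. The three faces at a vertex have different colors, so on the torus this walk is a simple closed curve. Its total turning is therefore $0$ or $\pm2\pi$, and it is nonzero only if the curve is contractible.

Let $T_1,T_2,T_3$ be the directions, in counterclockwise order, of the tripod at the first vertex, with the walk leaving along $T_1$. No edge is bent, so by Lemma~\ref{lem:tripod} the tripod at the next vertex is within $\theta'$ of the reflected tripod $-T_1,-T_2,-T_3$, and so on. The first six sides thus have tangents within $\theta'$ of
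\[
T_1,\ -T_3,\ T_2,\ -T_1,\ T_3,\ -T_2 ,
\]
which are the six directions $\pm T_i$ in counterclockwise order. Every side, together with the following corner, turns left by at least $\theta_0/2$, and six of them turn by $2\pi$ up to an error $\theta'$. So the walk is a contractible hexagon, which we lift to the plane.

Call its vertices $o_k$, with indices modulo $6$. Let side $k$ run from $o_k$ to $o_{k+1}$, and let $e_k$ be the $k$th direction in the list above. We rescale these six vectors, by factors bounded above and below, so that
\[
e_{k+3}=-e_k,\qquad e_{k+1}=e_k+e_{k+2}.
\]
The third edge at $o_k$, which we call its \emph{leg}, leaves in a direction within $\theta'$ of $-e_{k+1}$. To shrink the hexagon, we will prolong this leg inwards by material taken from side $k+1$.

\medskip\noindent\emph{Cutting the sides.}
Parametrize side $k$ at speed $|e_k|$ by $\gamma_k:[0,a_k]\to\mathbb R^2$. Extend $\gamma_k$ to $[0,a_k+a_{k+3}]$ by appending a translate of side $k+3$, run backwards. Then
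\begin{equation}\label{eq:reverse}
\gamma_{k+3}(t)=\gamma_k(a_k+a_{k+3}-t)+\text{const},\qquad |\gamma_k'-e_k|\le\theta' .
\end{equation}
Extend $\gamma_k$ linearly with velocity $e_k$ to all of $\mathbb R$, which preserves \eqref{eq:reverse}.

We have nine unknowns $t_1,\dots,t_6,m_1,m_2,m_3$, and we set $m_{k+3}=-m_k$. Use a translate of $\gamma_k[0,t_k]$ to prolong the leg at $o_{k-1}$, and a translate of $\gamma_k[t_k,a_k+m_k]$ as the new side $k$. As long as $0\le t_k\le a_k+m_k$ for all $k$, these twelve curves use every part of the six old sides exactly once, by \eqref{eq:reverse}. Each consists of at most two arcs of old sides. Put
\[
u_{k-1}=\gamma_k(t_k)-\gamma_k(0),\qquad d_k=\gamma_k(a_k+m_k)-\gamma_k(a_k).
\]
The new vertices are $o_k+u_k$, and the new side $k$ has displacement $o_{k+1}-o_k+d_k-u_{k-1}$. So the pieces fit together exactly if and only if
\begin{equation}\label{eq:close}
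d_k=u_{k-1}-u_k+u_{k+1},\qquad k=1,\dots,6 .
\end{equation}
These are twelve scalar equations, but they are redundant. By \eqref{eq:reverse}, $d_{k+3}=d_k$. The right sides of equations $k$ and $k+3$ differ by $\pm\sum_j(-1)^ju_j$, the same vector for every $k$. Hence \eqref{eq:close} is equivalent to its first three equations together with $\sum_j(-1)^ju_j=0$. This leaves eight scalar equations.

\medskip\noindent\emph{Solving the equations.}
Define $\Phi:\mathbb R^9\to\mathbb R^9$ by
\[
\Phi(t,m)=\Bigl(t_1,\ \sum_j(-1)^ju_j,\ (u_{k-1}-u_k+u_{k+1}-d_k)_{k=1,2,3}\Bigr).
\]
Let $\Phi_0$ be the linear map obtained when $u_{k-1}=t_ke_k$ and $d_k=m_ke_k$. In that case \eqref{eq:close} reads
\[
m_ke_k=(t_k-t_{k+1})e_k+(t_{k+2}-t_{k+1})e_{k+2}.
\]
Since $e_k$ and $e_{k+2}$ are independent, its solutions are $t_1=\dots=t_6$, $m=0$. Thus $\Phi_0$ is invertible. Its inverse is uniformly bounded, because a linear map of bounded distortion takes the $e_k$ to the sixth roots of unity.

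Now $\Phi(0)=0$, and $\Phi-\Phi_0$ has Lipschitz constant at most $\theta'$. For small $\theta$, the contraction principle shows that $\Phi$ is a bi-Lipschitz bijection. Let $(t(s),m(s))=\Phi^{-1}(s,0,\dots,0)$ for $s\ge0$. This solves \eqref{eq:close}, is $C$-Lipschitz in $s$, and satisfies
\[
|t_k(s)-s|\le s/4,\qquad |m_k(s)|\le s/4 .
\]
The parameter length $a_k+m_k-t_k$ of side $k$ is therefore at most $a_k-s/2$.

\medskip\noindent\emph{Stopping.}
Perform this deformation periodically in the plane, keeping the rest of $\cN$ fixed. Stop at the first time $s^*$ at which two edges without a common vertex are at distance $\ell$. Initially all such pairs are farther apart, by Lemma~\ref{lem:net}(ii). Sides $k-1$ and $k+1$ are such a pair, so $s^*\le Cn^2$, and no side has vanished by time $s^*$.

Up to time $s^*$, every edge has all its tangents in a cone of aperture $\theta'$, and the three cones at a vertex are close to the directions of a tripod. So two edges with a common vertex meet only there, and they satisfy (T3). In particular there are no double edges. Any two distinct vertices therefore lie on two disjoint edges, and are at distance at least $\ell$. Thus $\cN_s$ is a tame network for $s\le s^*$. It is a rearrangement with at most $24$ arcs, whose fixed part contains the old legs. At time $s^*$, Lemma~\ref{lem:defect}(b) applies.
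\end{proof}

\subsection{Proofs of Theorems \ref{thm:key} and \ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
We have $\|g-\Pi g\|^2=\|g-\bar g\|^2+\mu(\bar g^2;\hat\sigma\text{ nonconstant})$. Theorem~\ref{thm:fiber} bounds the first term. For large $K$, the irregular skeletons contribute at most $n^{-3}\|g\|^2+\poly\,\cE(g)$ to the second, by Corollary~\ref{cor:reg} with $t=r$. A regular nonconstant skeleton has a nonempty network. By Lemmas~\ref{lem:bent}, \ref{lem:stripe} and~\ref{lem:hex}, it belongs to the set $\cA$ of Proposition~\ref{prop:block}, which bounds the remaining contribution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $n^A$ for the polynomial in Theorem~\ref{thm:key}. Taking $g=1$ and using symmetry gives $\mu(\hat\sigma\equiv a)\ge1/(2q)$ for each color $a$.

(a) On the kernel of $\Pi$, which has codimension $q$, we have $\|g\|^2\le2n^A\cE(g)$. So $\lambda_q\ge1/(2n^A)$ by the min-max principle. For the other bound, (F1) shows that all contours have diameter less than $n/50$, except with probability $e^{-cn}$. An update merges at most four contours, so from such a configuration it cannot change $\sigma^{[n/10]}$. The $q$ disjoint events $\{\sigma^{[n/10]}\equiv a\}$ therefore have probability close to $1/q$, and their indicators have Dirichlet form at most $e^{-cn}$. Hence $\lambda_{q-1}\le e^{-cn}$.

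(b) The initial density has norm at most $e^{Cn^2}$. Let $f$ be the density at a time $t\ge n^{A+5}$. Write $f=f'+f''$, where $f'$ is the component with eigenvalues at most $n^{-A-2}$. Then $\|f''\|\le1/n$, and Theorem~\ref{thm:key} gives $\|f'-\Pi f'\|^2\le2n^{-2}\|f'\|^2$. Also $\|\Pi f'\|\le\sqrt{2q}\,\mu(|f'|)\le C$, so $\|f'\|\le C$. It follows that $\|f-\Pi f\|\le C/n$. Finally, $\Pi f$ is the density of a nonnegative combination of the $\mu^a$, with total mass $1-O(1/n)$.

(c) If $g$ is invariant under color permutations, then $\Pi(g-b)=0$ for some constant $b$. Hence $\Var(g)\le\|g-b\|^2\le2n^A\cE(g)$. The semigroup preserves invariant functions, so $\|\nu_t-\mu\|_{\rm TV}\le\exp(Cn^2-t/(2n^A))$.
\end{proof}

\appendix

\section{Proof of Proposition \ref{prop:reg}}\label{app:reg}

The strategy is that of~\cite{CDIV}, and the coarse graining in Lemma~\ref{lem:coarse} follows~\cite{CIV}. We give full proofs because we need a different form of the conclusion. By a \emph{forest} we mean any finite union of segments and points. Lengths are measured with $\tau$, and $B_\rho=\{\tau\le\rho\}$.

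\begin{lemma}\label{lem:steiner}
There is $M\ge4$ with the following property. Let $\cT$ be a forest with no isolated points in $[-M/2,M/2]^2$. Suppose that for every $B_\rho$ in this square, $\cT\cap B_\rho$ is shortest among forests that make at least the same connections between the points of $\cT\cap\partial B_\rho$. Then either $\cT\cap B(0,2)$ is empty or a chord, or $\cT$ coincides with a tripod in the interior of some such $B_\rho$ that contains $B(0,2)$ and the vertex of the tripod.
\end{lemma}
\begin{proof}
The set $\cW$ is strictly convex and invariant under rotation by $\pi/2$. Considering an inscribed square shows that its circumradius is less than $\sqrt2$ times its inradius. So if two forces $f,f'$ make an angle of at most $\pi/2$, then $f+f'\notin\cW$. This means that $\langle f+f',u\rangle>\tau(u)$ for some $u$. Two segments leaving a point with these forces can then be shortened: move their common end by a small multiple of $u$, and join it to its old position.

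Any four forces contain such a pair. By compactness, any four points of $\partial B_1$ can be connected to the origin by a forest of length at most $4-c$.

Let $m(\rho)$ be the length of $\cT\cap B_\rho$, and let $k(\rho)=|\cT\cap\partial B_\rho|$. Then $m'\ge k$ almost everywhere. Comparison with an inscribed polygon gives $m\le C\rho$. When $k\ge4$, comparison with the improved cone gives $m\le(k-c)\rho$, and hence $(m/\rho)'\ge c/\rho$. So for any $\rho_0$, if $M$ is large enough, some $\rho\ge\rho_0$ in the allowed range has $k(\rho)\le3$.

For this $\rho$, the set $\cT\cap B_\rho$ has at most one nontrivial component, and it is a shortest tree on two or three boundary points. Such a tree is a segment, or three segments from an interior point, or two segments from a boundary point. In the second case the forces sum to zero, so we have a tripod. In the third case the angle between the segments is bounded below, by the first paragraph. For large $\rho_0$, at most one of them then meets $B(0,2)$.
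\end{proof}

Let $G$ be the graph dual to the edges that touch $Q$. From now on, paths and clusters are dual, and $s=\sqrt L$.

\begin{lemma}\label{lem:coarse}
Let $X$ be a set of vertices of a subgraph of $G$. To each configuration on the subgraph one can associate vertices $y_1,\dots,y_N$ such that:
\begin{enumerate}
\item[(i)] each $y_i$ is within $\tau$-distance $(1+o(1))s$ of $X$ or of an earlier $y_j$;
\item[(ii)] every vertex connected to $X$ is within $\tau$-distance $4s$ of $X\cup\{y_1,\dots,y_N\}$;
\item[(iii)] under the free measure on the subgraph, $N\ge j$ has probability at most $e^{-(1-o(1))sj}$, uniformly in $j\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y_0=X$. Suppose some vertex connected to $X$ is at $\tau$-distance more than $2s$ from $Y_{i-1}$. Take an open path to it from $X$, and let $y_i$ be the vertex following its last visit to $Y_{i-1}$. Put $Y_i=Y_{i-1}\cup(y_i+B_{s+\sqrt s})$. Stop when there is no such vertex. This gives (i) and (ii).

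For each $i$, the following event $A_i$ occurs: $y_i$ is joined to the outside of $y_i+B_s$ by an open path avoiding $Y_{i-1}$. Given the sequence $(y_i)$, these are increasing events with $\phi(A_i)\le Cse^{-s}$. They depend on edge sets $V_i$ at mutual distance at least $c\sqrt s$.

Condition on all edges outside a neighborhood of $V_i$ of width $c'\sqrt s$, with $c'<c$. By (F1), whatever happens in $V_i$, with probability at least $1/2$ no open path crosses from the outside of this neighborhood to $V_i$. Given the cluster of the outside, on this event $V_i$ lies in a region with free boundary, whose measure is dominated by $\phi$. So the conditional probability of $A_i$ is at most $2\phi(A_i)$. Thus $\phi(A_1\cap\dots\cap A_j)\le(Cse^{-s})^j$. There are at most $(CL^2)^j$ sequences, and free measures are dominated by $\phi$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
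Take $z=0$, and let $X$ be the boundary of $G$. Call a coloring \emph{supported} by a set of dual edges if it has the prescribed spins outside $Q$, and all its disagreeing edges that touch $Q$ are dual to edges of the set. In the Edwards--Sokal coupling, the dual configuration $\omega$ has the free measure on $G$, conditioned on the event $\cD$ that $\omega$ supports some coloring. This event is increasing. By planar duality it depends only on which vertices of $X$ are connected. Opening the boundary of $G$ shows that it has probability at least $e^{-CL}$.

Let $\cC$ be the union of the clusters of $X$. Call $\omega$ \emph{good} if every coloring supported by $\cC$ is $\eps L$-close to a model in $B(0,L)$. It suffices to show that $\omega$ is good except with probability $e^{-c_\eps L}$. Indeed, given $\cC$ the other edges have a free measure. By (F1), all other clusters have diameter less than $t$, except with probability $CL^2e^{-ct}$. On that event, erase from $\sigma$ the contours inside $G$ that avoid $X$ and have diameter less than $t$. The result is supported by $\cC$ and equals $\sigma^{[t]}$ in $B(0,L)$.

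\medskip\noindent\emph{Reduction to finitely many terminals.}
By Lemma~\ref{lem:coarse}, except with conditional probability $e^{-L}$, $\cC$ is within $Cs$ of $X$ and of at most $CL/s$ further points. Let $Q_R$ be the square of radius $R$. By averaging, there is then $R\in[ML,2ML]$ such that $\cC\cap\partial Q_R$ is covered by a bounded number of discs of radius $Cs$.

For each $R$, explore the clusters of $X$ using only edges not contained in $Q_R$. Let $X_R\subset\partial Q_R$ be the set of vertices of $Q_R$ that are reached. By a union bound over $R$, it is enough to bound the probability of not being good, given an exploration in which $X_R$ is covered as above. Then $|X_R|=O(s)$. The unexplored edges include all those in $Q_R$. Their law is a random-cluster measure with some wiring of $X_R$, conditioned on $\cD$. Before this conditioning, its density with respect to the free measure is $e^{O(s)}$. Also $\cD$ now depends only on the connections between vertices of $X_R$.

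Suppose the desired bound fails. Then along a sequence of such explorations with $L\to\infty$, the probability of not being good is $e^{-o(L)}$. Rescale by $1/L$. Passing to a subsequence, $Q_R$ converges to a square, and $X_R$ is contained in arcs of $\partial Q_R$ that shrink to distinct points $x_1,\dots,x_k$.

Call a partition of these points \emph{admissible} if $\cD$ holds when, for each block, all vertices of $X_R$ in the corresponding arcs are connected. We may assume that the family of admissible partitions does not depend on $L$. It is closed under coarsening. A forest containing the $x_i$ is admissible if the partition into its components is. Let $m$ be the least length of an admissible forest. The minimum is attained, since forests with at most $2k$ segments suffice.

\medskip\noindent\emph{The clusters approach a minimal forest.}
We claim that $\cD$ has probability at least $e^{-(m+o(1))L}$. Coordinatewise projection onto the square does not increase $\tau$-length, by the reflection symmetries of $\tau$. So there is a minimal forest inside the square. Shrink it slightly towards the center. Each of its segments is followed by a chain of connections of large fixed length. As $\phi$ is the increasing limit of free measures, FKG and the definition of $\tau$ give the required rate for each segment. Opening the boundary arcs and joining them to the shrunken forest has arbitrarily small cost on the scale $L$. This proves the claim.

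Apply Lemma~\ref{lem:coarse} to $X_R$ and the unexplored edges. For every fixed $\alpha>0$, the conditional probability that $sN>(m+\alpha)L$ is exponentially small in $L$. So along a further subsequence there are configurations $\omega\in\cD$ that are not good and have $sN\le(m+o(1))L$.

For such an $\omega$, form a forest from the boundary arcs and the segments given by Lemma~\ref{lem:coarse}(i). Join components that come within $10s$ of each other, using at most $k$ more segments. After rescaling and attaching the $x_i$, this is an admissible forest of length $m+o(1)$. By (ii), the unexplored part of $\cC$ lies within $o(1)$ of it.

A minimal subforest making the same connections consists of at most $2k$ paths between the $x_i$ and branch points. Replacing each path by its chord gives an admissible forest, which has length at least $m$. So each path exceeds its chord by $o(1)$, and the rest of the forest has length $o(1)$. By strict convexity, each path is within $o(1)$ of its chord. Along a subsequence the branch points converge. Thus the unexplored part of $\cC$, which contains $\cC\cap Q_R$, lies within $o(1)$ of a fixed minimal admissible forest $\cT$. Lemma~\ref{lem:steiner} applies to $\cT$.

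\medskip\noindent\emph{Colors.}
Since $\omega$ is not good, $\cC$ supports a coloring $\zeta$ that is not $\eps L$-close to a model in $B(0,L)$. Along a subsequence, $\zeta$ converges to a constant color on each component of $[-M/2,M/2]^2\setminus\cT$.

Suppose the two sides of a segment of $\cT$ in this square had the same color. Take a small square $S$, centered on the segment, that meets no other part of $\cT$. Recolor $S$ with this color. The new coloring is supported by the part of $\cC$ outside $S$, together with edges within $o(1)$ of the two points $\cT\cap\partial S$. This edge set lies in $\cD$, and its unexplored part is within $o(1)$ of $\cT\setminus\operatorname{int}S$. So $\cT\setminus\operatorname{int}S$ is admissible, contradicting minimality.

Hence the colors differ across every segment. By Lemma~\ref{lem:steiner}, the limit coloring agrees with a model in $B(0,2)$. For large $L$, $\zeta$ is then $\eps L$-close to that model in $B(0,L)$, a contradiction.
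\end{proof}

\section{Equilibrium bounds}\label{app:eq}

\begin{proof}[Proof of Lemma~\ref{lem:pure}]
Let $\psi_D$ be the primal random-cluster measure in which $D^c$ is wired and all edges not touching $D$ are open. It increases when $D$ decreases. A sample of $\mu_D$ is obtained by giving color $1$ to the cluster of $D^c$ and independent uniform colors to the other clusters. This proves (c).

In any box, and given the edges outside it, $\psi_D$ dominates the free measure. So by (F1), for large $\kappa$, with probability at least $1-n^{-20}$ there is no dual path of diameter $r/100$. This proves (a). On the same event, by planar duality, all open paths of diameter at least $r/10$ belong to one cluster. Since $D$ is anchored, this is the cluster of $D^c$.

Let $e$ be an edge, and let $B$ be the square of radius $r/4$ about it. With probability at least $1-n^{-20}$, the outermost open circuit in $B$ around $e$ exists and is joined to $D^c$ without using edges inside it. Given this circuit and the edges outside it, the measure inside dominates $\psi_{D\cap B}$. Hence
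\[
0\le\psi_{D\cap B}(e\text{ open})-\psi_D(e\text{ open})\le n^{-20}.
\]

For (b), by comparing both domains with $D\cap D'$, we may assume $D'\subset D$. Couple $\psi_D$ and $\psi_{D'}$ monotonically. By the last display, they agree on all edges within $r/2$ of $A$, except with probability $Cn^{-18}$. Outside a further event of probability $n^{-20}$, every cluster of the smaller configuration that meets $A$ either is the cluster of $D^c$ or has diameter less than $r/10$. In the first case its sites get color $1$ in both configurations. In the second case it is the same cluster in both, and we give it the same color.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDC} {\sc V.~Beffara} and {\sc H.~Duminil-Copin}. The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. {\it Probability Theory and Related Fields} {\bf 153} (2012), pp.~511--542.

\bibitem{BKMP} {\sc N.~Berger, C.~Kenyon, E.~Mossel} and {\sc Y.~Peres}. Glauber dynamics on trees and hyperbolic graphs. {\it Probability Theory and Related Fields} {\bf 131} (2005), pp.~311--340.

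\bibitem{BS} {\sc A.~Blanca} and {\sc A.~Sinclair}. Random-cluster dynamics in $\Z^2$. arXiv:1510.06762.

\bibitem{CIV} {\sc M.~Campanino, D.~Ioffe} and {\sc Y.~Velenik}. Fluctuation theory of connectivities for subcritical random cluster models. {\it Annals of Probability} {\bf 36} (2008), pp.~1287--1321.

\bibitem{CMT} {\sc P.~Caputo, F.~Martinelli} and {\sc F.L.~Toninelli}. Mixing times of monotone surfaces and SOS interfaces: a mean curvature approach. {\it Communications in Mathematical Physics} {\bf 311} (2012), pp.~157--189.

\bibitem{CDIV} {\sc L.~Coquille, H.~Duminil-Copin, D.~Ioffe} and {\sc Y.~Velenik}. On the Gibbs states of the noncritical Potts model on $\Z^2$. {\it Probability Theory and Related Fields} {\bf 158} (2014), pp.~477--512.

\bibitem{DR} {\sc J.~Denholm} and {\sc S.~Redner}. Topology-controlled Potts coarsening. {\it Physical Review E} {\bf 99} (2019), 062142.

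\bibitem{DRT} {\sc H.~Duminil-Copin, A.~Raoufi} and {\sc V.~Tassion}. Sharp phase transition for random-cluster and Potts models via decision trees. {\it Annals of Mathematics} {\bf 189} (2019), pp.~75--99.

\bibitem{FC} {\sc E.E.~Ferrero} and {\sc S.A.~Cannas}. Long-term ordering kinetics of the two-dimensional $q$-state Potts model. {\it Physical Review E} {\bf 76} (2007), 031108.

\bibitem{GG} {\sc S.~Ganguly} and {\sc R.~Gheissari}. Polynomial mixing for 2D Ising with plus boundary conditions. arXiv:2611.31180.

\bibitem{GS} {\sc R.~Gheissari} and {\sc A.~Sinclair}. Low-temperature Ising dynamics with random initializations. arXiv:2106.11296.

\bibitem{GSly} {\sc R.~Gheissari} and {\sc A.~Sly}. Rapid phase ordering of Ising dynamics on $\Z^2$. arXiv:2605.08052.

\bibitem{Gri} {\sc G.~Grimmett}. {\it The Random-Cluster Model}. Springer, Berlin, 2006.

\bibitem{JS} {\sc M.~Jerrum} and {\sc A.~Sinclair}. Approximating the permanent. {\it SIAM Journal on Computing} {\bf 18} (1989), pp.~1149--1178.

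\bibitem{Lif} {\sc I.M.~Lifshitz}. Kinetics of ordering during second-order phase transitions. {\it Soviet Physics JETP} {\bf 15} (1962), pp.~939--942.

\bibitem{LMRRW} {\sc K.~Liu, S.~Mohanty, P.~Raghavendra, A.~Rajaraman} and {\sc D.X.~Wu}. Locally stationary distributions: a framework for analyzing slow-mixing Markov chains. arXiv:2405.20849.

\bibitem{LMST} {\sc E.~Lubetzky, F.~Martinelli, A.~Sly} and {\sc F.L.~Toninelli}. Quasi-polynomial mixing of the 2D stochastic Ising model with ``plus'' boundary up to criticality. {\it Journal of the European Mathematical Society} {\bf 15} (2013), pp.~339--386.

\bibitem{Mar} {\sc F.~Martinelli}. On the two-dimensional dynamical Ising model in the phase coexistence region. {\it Journal of Statistical Physics} {\bf 76} (1994), pp.~1179--1246.

\bibitem{MS} {\sc F.~Martinelli} and {\sc A.~Sinclair}. Mixing time for the solid-on-solid model. arXiv:1008.0125.

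\bibitem{MT} {\sc F.~Martinelli} and {\sc F.L.~Toninelli}. On the mixing time of the 2D stochastic Ising model with ``plus'' boundary conditions at low temperature. {\it Communications in Mathematical Physics} {\bf 296} (2010), pp.~175--213.

\bibitem{Saf} {\sc S.A.~Safran}. Domain growth of degenerate phases. {\it Physical Review Letters} {\bf 46} (1981), pp.~1581--1584.

\bibitem{Vil} {\sc J.~Villain}. Commensurate-incommensurate transition of krypton monolayers on graphite: a low temperature theory. {\it Surface Science} {\bf 97} (1980), pp.~219--242.

\end{thebibliography}
\end{document}
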